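\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathbf O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}

\title{Genus-$g$ helicoids without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every sufficiently large $g$ we construct properly embedded minimal surfaces in $\R^3$ with genus $g$, one end, and no symmetry. Their number, up to similarity, grows faster than any power of $g$. Thus Bobenko's symmetry conjecture fails for embedded helicoids with handles, and so does the uniqueness conjecture of Meeks and Rosenberg.
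\end{abstract}
\maketitle

\section{Introduction}
We construct a new class of complete, embedded minimal surfaces in $\R^3$ with finite genus and one end. Following Bernstein and Breiner \cite{BB1}, let $\mathcal E(1,g)$ be the space of such surfaces of genus $g$. The only non-flat elements of $\mathcal E(1,0)$ are helicoids \cite{CM,MR}. For $g\ge1$ every element is asymptotic to a helicoid \cite{BB2,MP2} and is called a genus-$g$ helicoid. Examples were found in genus one in \cite{HKW,WHW,HW}, and in every genus by Hoffman, Traizet and White \cite{HTW}. They are all invariant under three half-turns, and their constructions depend on this.

Two conjectures express the belief that these examples are typical. Bobenko \cite{Bo} conjectured that every helicoid with handles is invariant under a half-turn about a normal line. Meeks and Rosenberg conjectured that there is exactly one genus-$g$ helicoid up to similarity; see \cite{MP1}. There is good evidence for both in genus one. Bernstein and Breiner proved that $\mathcal E(1,1)$ is compact modulo similarities \cite{BB1}, and that its elements have Bobenko's symmetry, as do the hyperelliptic elements of $\mathcal E(1,g)$ \cite{BB3}. Recently Ji, Liu, Xie and Yang \cite{JLXY} proved the uniqueness of the genus-one helicoid containing two orthogonal lines.

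Our main result is that both conjectures fail in every large genus. Write points of $\R^3$ as $(Z,h)\in\C\times\R$, and let $\mathcal H=\{(se^{it},t):s,t\in\R\}$ be the standard helicoid.

\begin{thm}\label{main}
For every $N$ there are $g_0$ and $c>0$ such that, for each $g\ge g_0$, the space $\mathcal E(1,g)$ contains at least $g^N$ pairwise non-similar surfaces $\Sigma$, asymptotic to $\mathcal H$, with the following properties.
\begin{enumerate}
\item The identity is the only isometry of $\R^3$ preserving $\Sigma$.
\item $\Sigma\cap\{|Z|\le\exp(cg^{1/3})\}$ is connected and simply connected.
\end{enumerate}
\end{thm}
\begin{rem}
By Schwarz reflection, these surfaces contain no line. A key step in \cite{BB1} bounds the distance from the handle of a genus-one helicoid to the axis. By (2), any such bound in genus $g$ is at least $\exp(cg^{1/3})$. We do not estimate $g_0$.
\end{rem}

The handles are small catenoidal necks joining consecutive sheets of a helicoid. They are arranged in $M$ vertical columns, the $m$-th of which has $k_m$ levels with a ring of $n_m$ necks on each level. Call a compact component of the set where the normal is horizontal a \emph{waist}. Theorem \ref{main} follows from the freedom in the next statement.

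\begin{thm}\label{constr}
For each sufficiently large $M$ there are $\mu>0$ and $k_0$ with the following property. Let $k\ge k_0$ be an integer. For $1\le m\le M$ let $k_m\in\{k,k+1\}$, and let $n_m$ be an odd integer with $|n_m-k^2/(2\mu)|\le k^{3/2}$. Put $g=\sum k_mn_m$. Then there are $\Sigma\in\mathcal E(1,g)$ asymptotic to $\mathcal H$, and $Z_0\in\C$ with $R=|Z_0|\ge e^k$, such that:
\begin{enumerate}
\item $\Sigma$ has exactly $g$ waists, and for each $m$ exactly $k_mn_m$ of them lie in the cylinder $\{|Z-e^{2\pi im/M}Z_0|\le R/M\}$;
\item $\Sigma\cap\{|Z|\le R'\}$ is homeomorphic to a strip for $e^6\le R'\le R/2$.
\end{enumerate}
\end{thm}

The proof builds on Traizet's method of opening nodes, with which he found an asymmetric surface of finite total curvature \cite{T}. The force between necks in \eqref{modelF} is his, as is the use of concentric rings of necks. Traizet and Weber \cite{TW} applied the method to periodic helicoids. We describe the Weierstrass data by spinors with an essential singularity, as in \cite{Bo}. The variational structure of the period problem is a version of the Lagrangian property found by P\'erez and Ros \cite{PR}.

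There is an obstruction to any construction of this kind: a neck far from the axis is pulled towards the axis. (A related force computation is used in \cite{HTW} to keep handles from escaping.) The new point is that a competing force appears when the number of necks is large. A tall column of necks draws the sheets together. This changes the pitch of the helicoid near its axis, and the change repels the column. At distance $e^{cT}$ from the axis the two forces can balance, provided there are several columns, each with about $T$ levels and $T^2$ necks per level. So there is no small parameter at fixed genus, and all estimates must be uniform in $g$. What makes this feasible is that the errors are exponentially small in $T$, while $g$ is polynomial in $T$.

The paper is organized as follows. In Section \ref{limit} we solve the variational problem that governs the limit $T\to\infty$. In Section \ref{data} we construct Weierstrass data and compute their periods. In Section \ref{columns} we balance the necks within each column. In Section \ref{proofsec} we close the remaining periods and prove embeddedness, which gives Theorem \ref{constr}. The torque on a column is too small to compute, so this last period problem is solved variationally. Section \ref{appl} deduces Theorem \ref{main}. Three standard lemmas are collected in Appendix \ref{app}.

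Throughout, $\epsilon\in(0,1)$ is a sufficiently small absolute constant, and the constants in $O(\epsilon)$ are absolute. We write $\mathbf 1=(1,\dots,1)\in\R^M$.

\section{The limiting variational problem}\label{limit}
Let $I=(-1,1)$, and extend functions in $H^1_0(I)$ by zero. In this section, norms and inner products are those of $L^2(\R)$. Let $|D|$ be the Fourier multiplier $|\xi|$, and put $N_d=|D|(1+e^{-2d|D|})$. Then
\begin{equation}\label{kernel}
\begin{aligned}
\pi N_d\Phi(t)&=\frac d{dt}\int\Phi'(s)\big(\log|t-s|+\log|2d+i(t-s)|\big)\,ds\\
&=\mathrm{p.v.}\int\big(\Phi(t)-\Phi(t+s)\big)\Big(\frac1{s^2}-\frac{4d^2-s^2}{(4d^2+s^2)^2}\Big)ds .
\end{aligned}
\end{equation}
The last kernel is positive. Hence the equations below obey the weak comparison principle, as one sees by testing with the negative part of a difference.

For $\mu>0$, $d>1$ and $\lambda\in(0,1)^M$, let $E(d,\lambda)$ be the maximum of
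\[
2\int\Phi-\pi\sum_{m=1}^M\Big(\lambda_m\|f_m'\|^2+\mu(d-\lambda_m)\|f_m\|^2\Big)-\frac\pi2\langle\Phi,N_d\Phi\rangle,\qquad \Phi=\sum_m f_m,
\]
over $f_1,\dots,f_M\in H^1_0(I)$. The function $f_m$ will be the vertical flux through the $m$-th column, $d$ will determine the distance to the axis, and $\lambda_m$ the width of the column. The unique maximizer solves
\begin{equation}\label{EL}
-\lambda_mf_m''+\mu(d-\lambda_m)f_m+\tfrac12N_d\Phi=1/\pi\quad\text{on }I.
\end{equation}
It depends analytically on $(d,\lambda)$, with values in $H^2(I)\subset C^1(\bar I)$, and
\begin{equation}\label{dE}
\begin{aligned}
\partial_{\lambda_m}E&=\pi\big(\mu\|f_m\|^2-\|f_m'\|^2\big),\\
\partial_dE&=\pi\langle\Phi',e^{-2d|D|}\Phi'\rangle-\pi\mu\sum_m\|f_m\|^2 .
\end{aligned}
\end{equation}

\begin{prop}\label{saddle}
For all sufficiently large $M$ there are $\mu>0$, $d_*>2$, and an analytic function $\lambda_*(d)\in(0,\epsilon)$ defined near $d_*$, such that:
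\begin{enumerate}
\item at $(d,\lambda_*(d)\mathbf 1)$ we have $\nabla_\lambda E=0$, and $\nabla^2_\lambda E$ is positive definite;
\item at $(d,\lambda_*(d)\mathbf 1)$ we have $(d-d_*)\,\partial_dE<0$ if $d\ne d_*$;
\item at $(d_*,\lambda_*(d_*)\mathbf 1)$ all the $f_m$ equal one function $f_*$, which satisfies $M\int f_*\le\epsilon d_*^2$ and $f_*\ge c(1-t^2)$ for some $c>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\mu=\gamma M$, with $\gamma$ to be chosen. If all $\lambda_m$ equal a number $\lambda$, then $f_m=\Phi/M$ by uniqueness, and $E$ equals
\begin{gather*}
e(d,\lambda)=\sup_\Phi\Big(2\int\Phi-\pi q(\Phi)\Big),\\
q(\Phi)=\frac\lambda M\|\Phi'\|^2+\gamma(d-\lambda)\|\Phi\|^2+\frac12\langle\Phi,N_d\Phi\rangle .
\end{gather*}
The maximizer is nonnegative and satisfies $e=\int\Phi=\pi q(\Phi)$. Since $\|\Phi\|^2\le C\langle\Phi,|D|\Phi\rangle$ for functions supported in $\bar I$, both $\|\Phi\|$ and $\int\Phi$ are at most an absolute constant $C_0$. Fix $d_1>2$ with $\epsilon d_1^2\ge C_0$.

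Suppose $d=d_1$ and $\gamma<d_1^{-2}$. A fixed test function bounds $\int\Phi$ from below. Also $|\int\Phi e^{-it\xi}dt|\ge\frac12\int\Phi$ for $|\xi|\le1$. Hence $\langle\Phi',e^{-2d_1|D|}\Phi'\rangle\ge c_1\|\Phi\|^2$, with $c_1>0$ depending only on $d_1$. Fix $\gamma<\min(c_1,d_1^{-2})$ and put $d_2=\gamma^{-1/2}$, so that $\xi^2e^{-2d_2|\xi|}<\gamma$ for all $\xi$. By \eqref{dE},
\begin{equation}\label{signs}
\partial_de(d_1,\lambda)>0>\partial_de(d_2,\lambda)\quad\text{for all $M$ and all }\lambda\in(0,1).
\end{equation}

The function $e$ is convex in $\lambda\in[0,\epsilon]$, and $e(d,0)$ is continuous and independent of $M$. As $M\to\infty$, $e(d,\epsilon)$ increases to the supremum in which the first term of $q$ is deleted. This exceeds $e(d,0)$, because the second term of $q$ has decreased. By compactness, $e(d,\epsilon)>e(d,0)$ on $[d_1,d_2]$ for all large $M$. Fix such an $M$ with $\mu>\pi^2/4$.

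We claim that $\|\Phi'\|\to\infty$ as $\lambda\to0$. Otherwise a weak limit $\Phi_0\in H_0^1(I)$ solves $\gamma d\Phi_0+\frac12N_d\Phi_0=1/\pi$. Since $|D|(1-t^2)_+^{1/2}=1$ on $I$, comparison gives $\Phi_0\ge c(1-t^2)^{1/2}$. This is impossible in $H^1_0(I)$. Thus $\partial_\lambda e\to-\infty$, and $e(d,\cdot)$ has a minimum at some $\lambda_*(d)\in(0,\epsilon)$. There $\nabla_\lambda E=0$, by symmetry.

The second derivative of $E$ in a direction $v\ne0$ of $\lambda$-space is a positive definite quadratic form evaluated on the derivative of the maximizer. By \eqref{EL}, it vanishes only if $v_m(f_m''+\mu f_m)=0$ for all $m$. This cannot happen, as $f_m$ is a nonzero, nonnegative element of $H^1_0(I)$ and $\mu>\pi^2/4$. This proves (1), and shows that $\lambda_*$ is unique and analytic on $[d_1,d_2]$. By \eqref{signs}, the analytic function $\partial_de(d,\lambda_*(d))$ changes from positive to negative at some $d_*$, which gives (2). Finally $N_d(1-t^2)_+$ is bounded above on $I$, so comparison gives the lower bound in (3).
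\end{proof}

\section{The Weierstrass data}\label{data}
\subsection{Parameters}
Fix $M$ and the objects of Proposition \ref{saddle}. We then take $\beta\in(0,\epsilon/M)$ sufficiently small, and finally $k$ sufficiently large. From now on, constants $C$ may depend on $M$, but not on $\beta$ or $k$. Let $k_m,n_m,g$ be as in Theorem \ref{constr}, and put
\[
T=\pi k/2,\qquad S=d_*T,\qquad r=e^{-2\epsilon T}.
\]
Then $2T^2/n_m\to\pi^2\mu$ and $g=O(T^3)$. We use three orders of magnitude.
\begin{itemize}
\item A quantity is \emph{tame} if it is $O(e^{C'\epsilon T})$ for an absolute constant $C'$. Powers of $T$ and absolute powers of $1/r$ are tame.
\item $\OO$ stands for $e^{-dT}$ times a tame quantity.
\item A quantity is \emph{negligible} if it is $O(e^{-T/C})$. Since $\epsilon$ is small, every $\OO$ that occurs is negligible.
\end{itemize}

The \emph{outer parameters} are $d$, $\lambda\in\R^M$, $\sigma\in\C^M$ and $\vartheta\in(\R/2\pi\mathbb Z)^M$. We require $\sum\sigma_m=0$ and $|\sigma_m|\le1/(2M)$. We keep $(d,\lambda)$ in a compact neighborhood of $(d_*,\lambda_*(d_*)\mathbf 1)$ on which $d\ge2$, $|d-d_*|\le1/10$, $0<\lambda_m<\epsilon$ and $\pi|f_m'-f_*'|\le\beta/4$. Set
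\begin{gather*}
\zeta_m=dT-iT+2\pi im/M+\sigma_m,\qquad Z_m=\tfrac12e^{\zeta_m},\\
\delta_m=e^{-\lambda_mT+i\vartheta_m},\qquad L_m=\log|2Z_m\delta_m|=(d-\lambda_m)T+O(1).
\end{gather*}
The $m$-th column will have center $Z_m$ and radius about $|Z_m\delta_m|$.

A \emph{sheet} is a pair $a=(m,l)$ with $0\le l\le k_m$; it is even or odd according to the parity of $l$. Put $t_a=2l/k_m-1$ and $\zeta_a=\zeta_m+\pi il$. Let $w_a=\zeta_a$ if $a$ is even and $w_a=-\bar\zeta_a$ if $a$ is odd. The parametrization $w\mapsto(\frac12(e^w-e^{-\bar w}),\im w)$ of $\mathcal H$ sends these points to consecutive sheets, nearly above $Z_m$.

A \emph{neck} is a triple $j=(m,l,\iota)$ with $1\le l\le k_m$ and $\iota\in\mathbb Z/n_m$. It has \emph{level} $l$ and joins the sheets $(m,l-1)$ and $(m,l)$. It has a size $c_j$ and a position $Z_j=Z_m(1+\delta_mx_j)$. Put $\hat c_j=(-1)^lc_j$ and
\[
F_{m,l}=\sum_\iota c_{(m,l,\iota)},\qquad F_{m,0}=F_{m,k_m+1}=0,\qquad \alpha_{m,l}=F_{m,l}-F_{m,l+1}.
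\]
So $\alpha$ sums to zero on each column. We call $(c,x)\in\R^g\times\C^g$ \emph{admissible} if
\[
T^{-3}<c_j<1,\quad |\alpha_a+\pi f_*'(t_a)|<\beta,\quad |x_j|<2,\quad |x_j-x_{j'}|>T^{-3},
\]
the last for distinct necks that share a sheet. If $a$ and $b$ are the even and odd sheets of $j$, set
\[
\zeta_j^+=\zeta_a+\log(1+\delta_mx_j),\qquad \zeta_j^-=\overline{\zeta_b+\log(1+\delta_mx_j)} .
\]
Let $\mathcal U\subset\C^{3g}$ consist of the points $(c,\zeta^+,\zeta^-)$ obtained from these by changing each $c_j$ by less than $T^{-4}$ and each $\zeta_j^\pm$ by less than $T^{-4}|\delta_m|$. The constructions in the next two lemmas are holomorphic on $\mathcal U$. By Cauchy's estimates, differentiating a bound then costs a tame factor, and only a power of $T$ if we differentiate in $(c,x)$.

\subsection{Opening the nodes}
We look for data of the form
\begin{equation}\label{forms}
\phi_+=\tfrac12e^wB^2dw,\qquad\phi_-=\tfrac12e^{-w}A^2dw,\qquad\phi_3=-iAB\,dw .
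\end{equation}
The form $\phi=(\phi_++\phi_-,\,i\phi_--i\phi_+,\,\phi_3)$ is null. So where $A$ and $B$ have no common zero, $\re\int\phi$ is a conformal minimal immersion, with
\[
dZ=\phi_++\overline{\phi_-},\qquad dh=\re\phi_3 .
\]
The helicoid is $A=B=1$. We first build singular data, in which the neck $j$ is a pair of poles $p_j,q_j$.

\begin{lem}\label{model}
There are points $p_j,q_j$ and rational functions $A_0,B_0$, depending holomorphically on the point of $\mathcal U$, with the following properties.
\begin{enumerate}
\item The poles of $A_0$ are the $p_j$, those of $B_0$ are the $q_j$, both functions equal $1$ at $\infty$, and
\begin{equation}\label{Theta}
A_0B_0=\Theta:=1+i\sum_j\hat c_j\Big(\frac1{w-p_j}-\frac1{w-q_j}\Big).
\end{equation}
\item On $\re w\ge-S/4$ we have $\log B_0=O(\epsilon)$ and $B_0'=O(\epsilon)S/(S+|w|)^{2}$. The same holds for $A_0(-w)$.
\item Let $\eta_0(w)=\frac12\int_{-S/4}^we^vB_0^2\,dv$ and $\xi_0(w)=\frac12\int_{S/4}^we^{-v}A_0^2\,dv$. The maps $\log2\eta_0(w)$ and $\log(-2\xi_0(-w))$ equal $w+O(\epsilon)$ on $\re w\ge-20$. If $\zeta+\varphi^+(\zeta)$ and $\zeta+\varphi^-(\zeta)$ are their inverses on $\re\zeta>T$, then
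\begin{equation}\label{pq}
p_j=\zeta_j^++\varphi^+(\zeta_j^+),\qquad q_j=-\zeta_j^--\varphi^-(\zeta_j^-).
\end{equation}
\end{enumerate}
In particular $\eta_0(p_j)=Z_j=\overline{\xi_0(q_j)}$ for admissible $(c,x)$.
\end{lem}
\begin{proof}
Let $\varphi^\pm$ be any holomorphic functions on $\re\zeta>T$ of sup norm less than $1$. Their derivatives are $O(1/T)$ on $\re\zeta\ge3T/2$. Define $p_j,q_j$ and $\Theta$ by \eqref{pq} and \eqref{Theta}. The poles belonging to a sheet $a$ lie within a negligible distance of one another and within $2$ of $w_a$, and their residues add up to $i\alpha_a$. Hence on $\Omega_0=\{|\re w|\le S/2\}\cup\{|w|\ge2S\}$,
\[
\Theta-1=i\sum_a\frac{\alpha_a}{w-w_a}+o(1).
\]
Replacing $\alpha_a$ by $-\pi f_*'(t_a)$ changes this by at most an absolute multiple of $M\beta$. What remains is a Riemann sum. After integration by parts, it is at most an absolute multiple of $Md_*^{-2}\int f_*$, up to $o(1)$. So $\Theta=1+O(\epsilon)$ on $\Omega_0$.

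The complement of $\Omega_0$ has a right and a left component. Let $\log A_0$ and $\log B_0$ be the Cauchy integrals of $\log\Theta$ over their respective boundaries. Then $A_0B_0=\Theta$, which continues both factors to rational functions, and (1) and (2) hold.

To estimate $\eta_0$, integrate first vertically and then horizontally. The vertical part is $O(e^{-S/4})$, by (2) and integration by parts. This gives $\log2\eta_0=w+O(\epsilon)$, and $\xi_0$ is treated in the same way. The inverse maps define a new pair $\tilde\varphi^\pm=O(\epsilon)$. The map $\varphi\mapsto\tilde\varphi$ is holomorphic on the unit ball, so by Cauchy's estimate it contracts the ball of radius $1/2$. Its fixed point gives (3).
\end{proof}

Given small numbers $\tau_j\neq0$, let $\Omega$ be the plane with the open discs of radius $|\tau_j|$ about $p_j$ and $q_j$ removed. Identify $p_j+z$ with $q_j-\tau_j^2/z$ for $|z|=|\tau_j|$. This gives a Riemann surface $\Sigma$ of genus $g$ with one end.

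\begin{lem}\label{open}
There are $\tau_j$, and holomorphic functions $A,B$ on $\Omega\cup\{\infty\}$ equal to $1$ at $\infty$, for which the forms \eqref{forms} are holomorphic on $\Sigma$. They depend holomorphically on the point of $\mathcal U$, and
\begin{equation}\label{tau}
4\tau_j^2\,\eta_0'(p_j)\xi_0'(q_j)=-c_j^2(1+\OO).
\end{equation}
At distance at least $2r$ from all $p_j,q_j$, both $A-A_0$ and $B-B_0$ are $\OO$. For $|\tau_j|\le|z|\le2r$, the functions $z(A-A_0)$ and $B-B_0$ are $\OO$ at $p_j+z$, and $A-A_0$ and $z(B-B_0)$ are $\OO$ at $q_j+z$.
\end{lem}
\begin{proof}
We seek $A-1$ and $B-1$ as sums, over the centers $v\in\{p_j,q_j\}$, of series in negative powers of $z=w-v$, normed in $L^2(|z|=r)$. Split the Laurent series of $e^{-z/2}A(v+z)$ into its part $A_v^+$ with nonnegative powers and its part $A_v^-$ with negative powers. Split $e^{z/2}B(v+z)$ likewise. Introduce unknowns $\kappa_j$, and put $\rho_j=e^{q_j-p_j}$, $\tau_j=\kappa_je^{(q_j-p_j)/2}$ and $z^*=-\kappa_j^2\rho_j/z$. Omitting $j$, consider the equations
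\begin{equation}\label{glue}
\begin{gathered}
A_p^-(z)=\frac\kappa zA_q^+(z^*),\qquad A_q^-(z)=-\frac{\kappa\rho}zA_p^+(z^*),\\
B_p^-(z)=\frac{\kappa\rho}zB_q^+(z^*),\qquad B_q^-(z)=-\frac\kappa zB_p^+(z^*),\\
\kappa A_q^+(0)B_p^+(0)=i\hat c .
\end{gathered}
\end{equation}
A solution extends to $|z|>|\tau|^2/r$. The first four equations say that $s=e^{-w/2}A$ and $s=e^{w/2}B$ both satisfy $s(p+z)=(\tau/z)s(q+z^*)$. So the forms \eqref{forms} descend to $\Sigma$.

Regard the $\rho_j$ as independent variables with $|\rho_j|\le r^3$. Then \eqref{glue} is a holomorphic system with tame bounds. At $\rho=0$ it is solved by $A_0$, $B_0$ and $\kappa=i\hat c/(A_0(q)B_0(p))$. We claim that its linearization there has a tame inverse.

The parts $\dot A_v^-,\dot B_v^-$ can be prescribed arbitrarily, with tame bounds. So it suffices to solve the following square system for $\dot\kappa$ and for functions $\dot A,\dot B$ that vanish at $\infty$ and have simple poles at the $p_j$ and the $q_j$ respectively:
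\begin{align*}
\Res_p\dot A-\kappa\dot A(q)-\dot\kappa A_0(q)&=\se_1,\\
\Res_q\dot B+\kappa\dot B(p)+\dot\kappa B_0(p)&=\se_2,\\
\dot\kappa A_0(q)B_0(p)+\kappa\dot A(q)B_0(p)+\kappa A_0(q)\dot B(p)&=\se_3 .
\end{align*}
For a solution, $\dot\Theta=\dot AB_0+A_0\dot B$ has residue $B_0(p)\se_1+\se_3$ at $p$ and residue $A_0(q)\se_2-\se_3$ at $q$. This determines $\dot\Theta$. Now $\dot\Theta/\Theta=\dot A/A_0+\dot B/B_0$ is the orthogonal decomposition of a function in $L^2(i\R)$ into the Hardy spaces of the two half-planes. This gives tame bounds for $\dot A(q_j)$ and $\dot B(p_j)$, then for $\dot\kappa$, and then for the residues. The claim follows.

The actual $\rho_j$ are $O(e^{-2dT})$, so Lemma \ref{IFT} gives a solution within $\OO$ of the singular one. Since $\tau_j=\OO$, the estimates for $|z|\ge|\tau_j|$ follow from \eqref{glue}.
\end{proof}

\subsection{The periods}
Let $\omega=-i\Theta\,dw$. For real $c$ we have $\re\omega=du$, where
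\[
u=\im w+\sum_j\hat c_j\log\Big|\frac{w-p_j}{w-q_j}\Big| .
\]

\begin{prop}\label{periods}
To each admissible $(c,x)$ and each value of the outer parameters one can smoothly assign data as in Lemma \ref{open}, and numbers $\cV_j\in\R$, $\cF_j\in\C$, $\cA\in\R$, with the following properties.
\begin{enumerate}
\item If all $\cV_j$ and $\cF_j$ vanish, then $dZ$ and $dh$ are exact on $\Sigma$.
\item With the same bounds for the first derivatives of the errors,
\begin{align}
\cV_j&=(-1)^l\big(u(p_j+\tau_j)-u(q_j-\tau_j)\big)+\OO,\label{Vj}\\
\cF_j&=\Res_{p_j}\frac{\omega^2}{d\eta_0}+\overline{\Res_{q_j}\frac{\omega^2}{d\xi_0}}+e^{-dT}\OO .\label{Fj}
\end{align}
\item At a point where all $\cV_j$ vanish, every variation of the parameters with tame velocity satisfies
\begin{equation}\label{action}
\dot\cA=\re\sum_j\cF_j(\dot Z_j+\mathrm{tame}).
\end{equation}
At such a point we also have
\begin{equation}\label{screw}
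\re\sum_j\cF_j(iZ_j+\mathrm{tame})=0 .
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Let $\sa_j$ be the positively oriented circle $|w-p_j|=2r$. It is homologous to the negatively oriented circle about $q_j$. Let $\sbb_j$ be a path in $\Omega$ from $q_j-\tau_j$ through $0$ to $p_j+\tau_j$, made of two segments with detours around the discs. It is closed in $\Sigma$. Since $4\phi_+\phi_-=-\phi_3^2$, Lemmas \ref{model} and \ref{open} give, on $\mathcal U$,
\begin{gather*}
\int_{\sa_j}\phi_3=2\pi i\hat c_j+\OO,\qquad\int_{\sbb_j}\phi_3=\int_{\sbb_j}\omega+\OO,\qquad\int_{\sbb_j}\phi_\pm=\tfrac12e^{\zeta_j^\pm}+\mathrm{tame},\\
\int_{\sa_j}\phi_+=\frac{\pi i}2\Res_{q_j}\frac{\omega^2}{d\xi_0}+e^{-dT}\OO,\qquad
\int_{\sa_j}\phi_-=-\frac{\pi i}2\Res_{p_j}\frac{\omega^2}{d\eta_0}+e^{-dT}\OO .
\end{gather*}
The class of $\sbb_j$ changes when a column makes a full turn. We therefore use the real homology class
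\[
\sbb_j^\circ=\sbb_j-\sum_{j'}\Big(\frac1{2\pi}\int_{\sbb_j}d\arg\frac{w-p_{j'}}{w-q_{j'}}\Big)\sa_{j'},
\]
which does not depend on the choice of path. The coefficients and their derivatives are tame.

Start from the point of $\mathcal U$ given by $(c,x)$, where $e^{\zeta_j^+}=-\overline{e^{\zeta_j^-}}=2Z_j$. By the formulas above and Lemma \ref{IFT}, there is a unique small change of $\im c$ and $\zeta^-$ after which $\int_{\sa_j}dh=0$ and $\int_{\sbb_j^\circ}dZ=0$ for all $j$. This change and its first derivatives are $\OO$. For the resulting data define
\[
\int_{\sbb_j}dh=(-1)^l\cV_j,\qquad\int_{\sa_j}dZ=\frac{\pi i}2\overline{\cF_j}.
\]
Then (1) and (2) hold.

For (3), consider any smooth family of data of the form \eqref{forms} on such surfaces. Near $\infty$ write
\[
A=1+a_1/w+\cdots,\qquad B=1+b_1/w+\cdots,\qquad AB=1+h_2/w^2+\cdots .
\]
A large circle bounds in $\Sigma$, so $\phi$ has no period on it. This is why $AB$ has no $1/w$ term. It also implies that $\phi_+$ has a primitive $\frac12e^w(1+2b_1/w+\cdots)$ with a convergent series. Indeed, the Borel transform $\hat b(s)$ of $B^2-1$ vanishes at $s=1$, so $\hat b(s)/(1-s)$ is again entire of exponential type. Similarly $\phi_-$ has a primitive $-\frac12e^{-w}(1+2a_1/w+\cdots)$. Hence, on a large circle,
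\[
\oint\Big(\int\dot\phi\Big)\cdot\phi=2\pi i\,(\dot b_1-\dot a_1+\dot h_2).
\]

Identify the surfaces of the family by diffeomorphisms that are the identity near $\infty$. Locally $\phi$ is a null vector times a scalar one-form, so the sum over the three components of $\phi\wedge\dot\phi$ vanishes. Let $\langle\cdot,\cdot\rangle$ be the intersection pairing of period classes, summed over the components, with the sign for which $\sa_j\cdot\sbb_j=1$. Riemann's bilinear relation gives $\langle\phi,\dot\phi\rangle=\dot\Xi$, where $\Xi=\pm2\pi i(b_1-a_1+h_2)$ with a universal sign. Taking imaginary parts, we find that
\[
\cA=-\frac1{2\pi}\big(\im\Xi+\langle\re\phi,\im\phi\rangle\big)\quad\text{satisfies}\quad\dot\cA=-\frac1\pi\langle\re\phi,\im\dot\phi\rangle .
\]

If all $\cV_j$ vanish, only the horizontal components contribute. The horizontal part of $\im\phi$ is $-i\phi_++i\overline{\phi_-}$. Its $\sa$-periods are tame and its $\sbb_j$-period is $-2iZ_j+\mathrm{tame}$, in $C^1$. The $\sbb$-periods of $dZ$ are tame combinations of its $\sa$-periods, and the intersection numbers $\sbb_j\cdot\sbb_{j'}$ are tame. This gives \eqref{action}. Finally, translating the data by $it$ in the $w$-plane rotates $\phi$ about the vertical axis and leaves $\cA$ unchanged. Applying the same computation to this family gives \eqref{screw}.
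\end{proof}

For distinct necks in the same column, let $K_{jj'}=2$ if their levels are equal and $K_{jj'}=-1$ if their levels are adjacent. Let $K_{jj'}=0$ otherwise, and put
\[
W=\frac12\sum_{j\ne j'}K_{jj'}c_jc_{j'}\log(x_j-x_{j'}).
\]

\begin{lem}\label{expand}
Up to errors that are negligible together with their first derivatives in $(c,x)$,
\begin{align}
\cV_j&=V_{m,l}-V_{m,l-1}+2c_j(\log c_j-L_m)+\re\frac{\partial W}{\partial c_j},\label{modelV}\\
\tfrac12Z_m\delta_m\cF_j&=\frac{\partial W}{\partial x_j}=\sum_{j'\neq j}\frac{K_{jj'}c_jc_{j'}}{x_j-x_{j'}}.\label{modelF}
\end{align}
Here, for $a=(m,l)$,
\begin{equation}\label{Va}
V_a=\im w_a-\lambda_mT\alpha_a+\sum_{b\ne a}\alpha_b\log|w_a-w_b|+\re U_a(\alpha).
\end{equation}
The function $U_a$ depends only on $\alpha,d,\sigma$. It is holomorphic and bounded by $C$ for complex $\alpha$ with $|\alpha_b+\pi f'_*(t_b)|<2\beta$.
\end{lem}
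\begin{proof}
The proof of Lemma \ref{model} also applies with all $\delta_m$ replaced by $0$. The fixed point then depends only on $\alpha,d,\sigma$, and is holomorphic in $\alpha$ on the stated set. The two contractions differ by a negligible amount, and hence so do their fixed points. In the second construction the poles of a sheet $a$ merge into one point $\tilde w_a=w_a+O(1)$, and $(\tilde w_a-\tilde w_b)/(w_a-w_b)=1+O(1/T)$.

Near an even sheet use the coordinate $x$ defined by $\eta_0=Z_m(1+\delta_mx)$. Near an odd sheet use $\bar\xi_0$ in place of $\eta_0$. For $|x|<3$, the definition of $u$ gives
\begin{equation}\label{ulocal}
u=V_a+\sum_{\text{level }l}c_j\log|x-x_j|-\sum_{\text{level }l+1}c_j\log|x-x_j|+\text{negligible},
\end{equation}
where $V_a=\im\tilde w_a+\sum_{b\ne a}\alpha_b\log|\tilde w_a-\tilde w_b|+\alpha_a\log|\delta_m(1+\varphi')|$ and $\varphi'=O(1/T)$ is the derivative of the second fixed point at the sheet. This has the form \eqref{Va}. The error in \eqref{ulocal} is the real part of a function that is holomorphic and negligible in $w$ and on $\mathcal U$, so it may be differentiated.

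Now \eqref{modelF} follows by computing the residues in \eqref{Fj}. By \eqref{tau}, the product of the two values of $|x-x_j|$ at $p_j+\tau_j$ and $q_j-\tau_j$ is $c_j^2e^{-2L_m}(1+\OO)$. So \eqref{Vj} gives \eqref{modelV}.
\end{proof}

\section{Balancing the columns}\label{columns}
Put $x_j^0=e^{\pi i(2\iota+l)/n_m}$. Let $\chi_j=\chi_l$ be $1$ if the level $l$ lies in the middle third of its column, and $0$ otherwise. In this section we solve the \emph{inner system}
\begin{equation}\label{inner}
\begin{gathered}
\cV_j=0,\qquad\tfrac12Z_m\delta_mx_j\cF_j=\chi_j(\Lambda_m+\Lambda_m'x_j),\\
\sum_{j\in m}\chi_j\log(x_j/x_j^0)=0,\qquad\sum_{j\in m}\chi_jx_j=0,
\end{gathered}
\end{equation}
for $(c,x)$ and multipliers $\Lambda_m,\Lambda_m'\in\C$. Here $j\in m$ means that $j$ lies in the $m$-th column. The \emph{model system} is obtained by substituting the right sides of \eqref{modelV} and \eqref{modelF}.

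\subsection{Rings}
A \emph{ring configuration} has $c_j=c_l=F_l/n$ and $x_j=r_lx_j^0$ in each column, with $r_l>0$. We omit the index $m$ when only one column is involved. Put $y_l=x_j^n=(-1)^lr_l^n$, and for $l'=l\pm1$ let
\[
\theta_{ll'}=y_l/(y_l-y_{l'})=1-\theta_{l'l}.
\]
Terms involving the levels $0$ and $k_m+1$ are always omitted. We call a variation \emph{invariant} if $\dot\Lambda'=0$ and both $\dot c_j$ and $\psi_j=\dot x_j/x_j$ are constant on each ring.

\begin{lem}\label{rings}
The model system has an admissible ring solution with $\Lambda'_m=0$. It depends smoothly on $(d,\lambda,\sigma)$, and $\alpha_a=-\pi f_m'(t_a)+o(1)$ uniformly. With $\ell=\min(l,k_m+1-l)$, it satisfies
\begin{gather}
\ell/C\le F_l\le C\ell,\qquad|\alpha_l-\alpha_{l-1}|\le3\beta,\qquad\theta_{ll'}=\tfrac12+O(\beta),\label{profile}\\
2\Lambda\sum_j\chi_j=\sum_l\alpha_l^2-\frac2n\sum_lF_l^2=O(\beta T).\label{virial}
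\end{gather}
On invariant variations, the linearized system has an inverse of norm at most $T^C$.
\end{lem}
\begin{proof}
First let $\alpha$ be arbitrary, with zero sum on each column and $|\alpha_a+\pi f_*'(t_a)|<\beta$. The first two bounds in \eqref{profile} follow from Proposition \ref{saddle}(3) and the continuity of $f_*'$. The bound in \eqref{virial} follows from $\|f_*'\|^2=\mu\|f_*\|^2$. Summing over rings gives
\[
x_j\frac{\partial W}{\partial x_j}=c_l\Big((n-1)c_l-\sum_{l'=l\pm1}F_{l'}\theta_{ll'}\Big).
\]
Put $G_l=F_lF_{l+1}(\theta_{l,l+1}-\frac12)$, with $G_0=G_{k_m}=0$. The force equations become
\begin{equation}\label{recur}
G_l-G_{l-1}=\tfrac12F_l(\alpha_l-\alpha_{l-1})-F_l^2/n-n\Lambda\chi_l .
\end{equation}
Since $\sum F_l(\alpha_l-\alpha_{l-1})=\sum\alpha_l^2$, they are solvable exactly when $\Lambda$ is given by \eqref{virial}. In particular $n\Lambda=O(\beta)$. Summing \eqref{recur} from the nearer end of the column gives $G_l=O(\beta\ell^2)$, and so $\theta_{ll'}=\frac12+O(\beta)$. The constraint $\sum\chi_l\log r_l=0$ now determines the radii, and
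\begin{equation}\label{radii}
(r_{l+1}/r_l)^n=1+O(\beta),\qquad\log r_l=O(1/T).
\end{equation}
These formulas and bounds extend holomorphically to complex $\alpha$.

The equations $\cV_j=0$ of the model become $V_l-V_{l-1}=2Lc_l-e_l$, where
\begin{equation}\label{el}
e_l=2c_l\log F_l+(\alpha_l-\alpha_{l-1}-2c_l)\log r_l+\sum_{l'=l\pm1}c_{l'}\log\theta_{ll'} .
\end{equation}
Thus $e_l=O(T^{-1}\log T)$. Sum over the levels, divide by $T$, and use \eqref{Va}. Modulo functions that are constant on each column, we obtain
\begin{equation}\label{alphaeq}
(\mathcal K\alpha)_a\equiv t_a+O(T^{-1}\log T),
\end{equation}
where for $a=(m,l)$
\[
(\mathcal K\alpha)_a=\lambda_m\alpha_a+\frac{2L_m}{n_mT}\sum_{l'\le l}F_{m,l'}-\frac1T\sum_{b\ne a}\alpha_b\log|w_a-w_b| .
\]
The error in \eqref{alphaeq} is the real part of a holomorphic function with the same bound. So its Lipschitz constant in the sup norm tends to $0$ on the set $|\alpha_a+\pi f'_*(t_a)|\le\beta/2$.

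We claim that $\mathcal K^{-1}$ is bounded by $C$ in the sup norm. Pair $\mathcal K\alpha$ with $\alpha$. The second term contributes positive multiples of $\sum F_{m,l}^2$. The $w_a$ are at mutual distance at least $4/M$, so by Lemma \ref{energy} the third contributes at least $-CT^{-1}\sum\alpha_a^2$. Hence $(T^{-1}\sum\alpha_a^2)^{1/2}\le C\|\mathcal K\alpha\|_\infty$. We also have $T^{-1}\sum_{b\ne a}\log^2|(w_a-w_b)/T|\le C$ and $\sum\alpha_b=0$. So the last two terms of $(\mathcal K\alpha)_a$ are bounded by $C\|\mathcal K\alpha\|_\infty+o(|\alpha_a|)$. As $\alpha$ has zero sum on each column, the claim follows.

Now take $\alpha_a^0=-\pi f_m'(t_a)$, corrected by $o(1)$ to have zero sums. By convergence of Riemann sums, $(\mathcal K\alpha^0)_a-t_a$ differs by $o(1)$ from the value at $t=t_a$ of
\begin{multline*}
-\pi\lambda_mf_m'(t)+\pi\mu(d-\lambda_m)\int_{-1}^tf_m\\
+\frac12\int\Phi'(s)\big(\log|t-s|+\log|2d+i(t-s)|\big)ds-t .
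\end{multline*}
This function is constant, by \eqref{kernel} and \eqref{EL}. The contraction principle therefore gives a solution $\alpha=\alpha^0+o(1)$ of \eqref{alphaeq}, at which the linearization has a bounded inverse.

Finally, \eqref{recur} is valid for complex $r_l$. Its linearization and the constraint determine $\dot\Lambda$, $\dot G_l$ and $\psi_l$ in turn, with polynomial bounds. Eliminating them leaves the linearization of \eqref{alphaeq}. This proves the last assertion.
\end{proof}

\subsection{Nondegeneracy}
The actual surface does not have the cyclic symmetry of the rings, so we must also control the other Fourier modes. When $\Lambda=0$, the force equations alone have a kernel close to the M\"obius field $\dot x=x^2$. It is removed by the coupling with the neck sizes.

\begin{lem}\label{nondeg}
At the solution of Lemma \ref{rings}, the linearized model system has an inverse of norm at most $T^C$.
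\end{lem}
\begin{proof}
The system is equivariant under rotating any one column by $2\pi/n_m$ and relabeling its necks. Also $V_a$ depends on $(c,x)$ only through $\alpha$. So it remains to treat one column, with $\dot c$ and $\psi=\dot x/x$ of mean zero on each ring. Let $|\cdot|$ be the Euclidean norm, and let a dot denote the complex bilinear product. The equations are
\begin{equation}\label{lin}
\begin{gathered}
-\mathcal R\dot c+\re J\psi=\se_1,\qquad J^t\dot c-\cL\psi-\dot\Lambda'\chi x=\se_2,\\
\sum\chi_jx_j\psi_j=\se_3 .
\end{gathered}
\end{equation}
Here $-\cL$ is the Hessian of $W$ in the variables $\log x_j$, and
\begin{align*}
(J\psi)_j&=\sum_{j'\ne j}K_{jj'}c_{j'}\frac{x_j\psi_j-x_{j'}\psi_{j'}}{x_j-x_{j'}},\\
(\mathcal R\dot c)_j&=2(L-1-\log c_j)\dot c_j-\sum_{j'\ne j}K_{jj'}\dot c_{j'}\log|x_j-x_{j'}| .
\end{align*}
Lemma \ref{energy}, applied on each sheet, gives $\dot c\cdot\mathcal R\dot c\ge(2L-C\log T)|\dot c|^2\ge T|\dot c|^2$.

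\emph{Step 1: formulas.} For $1\le\nu<n$, partial fractions give
\[
\sum_{z^n=y}\frac{z^{1-\nu}}{x-z}=\frac{nx^{n-\nu}}{x^n-y},\qquad\sum_{z^n=y}\frac{z^{1+\nu}}{x-z}=\frac{nx^\nu y}{x^n-y}.
\]
Put $s=\nu/n$. With sums over $l'=l\pm1$, it follows that
\begin{align}
J(b_lx^{-\nu})&=x^{-\nu}\Big[2(\nu-1)c_lb_l-\sum F_{l'}\theta_{ll'}(b_l-b_{l'})\Big],\label{Jplus}\\
J(b_lx^{\nu})&=x^{\nu}\Big[\big(\alpha_l-\alpha_{l-1}-2(\nu+1)c_l\big)b_l+\sum F_{l'}\theta_{l'l}(b_l-b_{l'})\Big],\label{Jminus}\\
\cL(b_lx^{-\nu})&=x^{-\nu}\Big[\big(\nu(\nu-1)c_l^2-\nu\Lambda\chi_l\big)b_l\notag\\
&\hspace{7em}+\sum F_lF_{l'}\theta_{ll'}(\theta_{l'l}-s)(b_l-b_{l'})\Big].\label{Lplus}
\end{align}
To obtain \eqref{Lplus}, observe that for $\psi=b_lx^{-\nu}$,
\[
-(\cL\psi)_j-\nu\psi_jx_j\frac{\partial W}{\partial x_j}=c_j\,x\frac{d}{dx}\Big|_{x=x_j}\sum_{j'\ne j}K_{jj'}c_{j'}\frac{b_lx^{1-\nu}-x_{j'}\psi_{j'}}{x-x_{j'}} .
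\]
Then use the first partial fraction identity and $x_j\,\partial W/\partial x_j=\Lambda\chi_l$.

\emph{Step 2: estimates.} For $1\le\nu<n/2$ let $Y_\nu$ be the space of vectors $\psi_j=v_l(x_j^0)^{-\nu}$. For $\nu=1$ we impose $\sum\chi_lr_lv_l=0$, which is the last equation of \eqref{lin} with $\se_3=0$. Put
\[
\|\psi\|^2=\|\bar\psi\|^2=n\sum_l\big(F_lF_{l+1}|v_l-v_{l+1}|^2+s^2F_l^2|v_l|^2\big).
\]
Let $Y$ be the orthogonal sum of the $Y_\nu$. By \eqref{profile} and the discrete Hardy inequality,
\[
\sum|v_l|^2\le C\sum F_lF_{l+1}|v_l-v_{l+1}|^2+C\sum\chi_l|v_l|^2 .
\]
On $Y_1$ the last term may be dropped, by Poincar\'e's inequality on the middle third. Since $s\ge1/(CT^2)$, we obtain $|\psi|\le CT\|\psi\|$ on $Y$ and $|\psi|\le C\|\psi\|$ on $Y_1$. By \eqref{radii}, $(r_{l+1}/r_l)^\nu=1+O(\beta s)$. So \eqref{Jplus} and \eqref{Jminus} give
\begin{equation}\label{Jbound}
\begin{gathered}
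|J\psi|\le C\|\psi\|,\qquad|J\bar\psi|\le C\beta T\|\psi\|\qquad(\psi\in Y),\\
|J\bar\psi|\le C\|\psi\|\qquad(\psi\in Y_1).
\end{gathered}
\end{equation}

In $\bar\psi\cdot\cL\psi$, the two terms of \eqref{Lplus} that couple $l$ and $l+1$ add up to $nF_lF_{l+1}$ times
\[
\big(v_l-v_{l+1}+O(\beta s|v|)\big)\Big(\big(\theta_{l,l+1}\theta_{l+1,l}-\tfrac s2\big)(\bar v_l-\bar v_{l+1})+O(\beta s|v|)\Big),
\]
where $|v|=|v_l|+|v_{l+1}|$. Also $\Lambda\chi_l=O(\beta c_l^2)$. Hence on $Y_\nu$,
\begin{multline*}
\bar\psi\cdot\cL\psi=n\sum_l\Big[\big(1-\tfrac1\nu\big)s^2F_l^2|v_l|^2+\big(\tfrac14-\tfrac s2\big)F_lF_{l+1}|v_l-v_{l+1}|^2\Big]\\+O(\beta)\|\psi\|^2 .
\end{multline*}
If $s\ge1/4$, the first term alone controls $\|\psi\|^2$. If $\nu=1$, the second does. Otherwise both coefficients are bounded below. So, for small $\beta$,
\begin{equation}\label{coercive}
\re(\bar\psi\cdot\cL\psi)\ge\|\psi\|^2/C\qquad(\psi\in Y).
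\end{equation}
The bilinear form of $\cL$ is symmetric. It vanishes on $Y\times Y$ and on $\bar Y\times\bar Y$, by orthogonality of characters.

\emph{Step 3: the exceptional direction.} As $n$ is odd, the vectors of mean zero on each ring with $\sum\chi_jx_j\psi_j=0$ form the space $Y\oplus\bar Y\oplus\C x$. The vector $x$ pairs under $\cL$ only with $Y_1$. For $\psi=b_lx^{-1}\in Y_1$, \eqref{Lplus} gives
\[
|x\cdot\cL\psi|=\Big|\sum F_lF_{l+1}(2\theta_{l,l+1}-1)(b_l-b_{l+1})\Big|\le C\beta T^{1/2}\|\psi\| .
\]
By \eqref{coercive} there is $\psi^*\in x+\bar Y_1$, with $\|\psi^*-x\|\le C\beta T^{1/2}$, which is $\cL$-orthogonal to all of $Y\oplus\bar Y\oplus\C x$.

By \eqref{Jminus}, $Jx=(\alpha_l-\alpha_{l-1}-4c_l)x$. By \eqref{virial},
\[
\sum_lF_l(\alpha_l-\alpha_{l-1}-4c_l)=-\frac2n\sum F_l^2+O(\beta T)\le-T/C .
\]
The Cauchy--Schwarz inequality gives $|Jx|\ge T^{1/2}/C$. By \eqref{Jbound}, $|J\psi^*|\ge T^{1/2}/C$ as well.

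\emph{Step 4: conclusion.} After subtracting a multiple of $1/x$ from $\psi$, we may assume $\se_3=0$. Write $\psi=\psi^++\psi^-+z\psi^*$, with $\psi^+\in Y$, $\psi^-\in\bar Y$ and $z\in\C$. Pair the second equation of \eqref{lin} with $\overline{\psi^+}$, $\overline{\psi^-}$ and $\psi^*$. Each of these annihilates $\chi x$. By \eqref{Jbound} and \eqref{coercive},
\[
\|\psi^+\|\le C\beta T|\dot c|+T^C|\se|,\quad\|\psi^-\|\le C|\dot c|+T^C|\se|,\quad|\dot c\cdot J\psi^*|\le T^C|\se| .
\]
Using \eqref{Jbound} again, $|J(\psi^++\psi^-)|\le C\beta T|\dot c|+T^C|\se|$. Since $|\re(zJ\psi^*)|=|z||J\psi^*|/\sqrt2$, the first equation of \eqref{lin} gives $|z|\le T^C(|\dot c|+|\se|)$. Pairing that equation with $\dot c$ gives
\[
T|\dot c|^2\le C\beta T|\dot c|^2+T^C|\se|(|\dot c|+|\se|).
\]
For small $\beta$ this bounds $\dot c$ by $T^C|\se|$. The same bound follows for $z$, $\psi$ and $\dot\Lambda'$. The system is square, so it is invertible.
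\end{proof}

\begin{prop}\label{innersol}
The inner system \eqref{inner} has a solution at negligible distance from that of Lemma \ref{rings}. It is a smooth function of the outer parameters, with tame first derivatives.
\end{prop}
\begin{proof}
The second derivatives of the model system are at most $T^C$ on a ball of radius $T^{-5}$. Apply Lemmas \ref{expand}, \ref{nondeg} and \ref{IFT}. Local uniqueness makes the solution single-valued in $\vartheta$. The derivatives of the equations in the outer parameters are tame, and hence so are those of the solution.
\end{proof}

\section{Proof of Theorem \ref{constr}}\label{proofsec}
\subsection{The remaining periods}
From now on $(c,x)$ is given by Proposition \ref{innersol}, so that $\cA$ is a function of the outer parameters. Put
\[
P_m=\sum_{j\in m}Z_j\cF_j,\qquad Q_m=\sum_{j\in m}(Z_j-Z_m)\cF_j,\qquad\Upsilon=\max_m(|P_m|+|Q_m|).
\]
By \eqref{inner},
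\[
Q_m=2\Lambda_m\sum_{j\in m}\chi_j,\qquad P_m-Q_m=\frac2{\delta_m}\sum_{j\in m}\chi_j\Big(\frac{\Lambda_m}{x_j}+\Lambda_m'\Big).
\]
Hence $\cF_j=\Upsilon\OO$, and all periods close if $\Upsilon=0$. Differentiating the constraints gives $\sum_{j\in m}\cF_j\,dx_j=0$. So \eqref{action} and \eqref{screw} become
\begin{equation}\label{dA}
\begin{gathered}
d\cA=\re\sum_m\big(P_m\,d\zeta_m+Q_m\,d\log\delta_m\big)+\Upsilon\OO,\\
\im\sum_mP_m=\Upsilon\OO .
\end{gathered}
\end{equation}
At a critical point of $\cA$, the numbers $Q_m$, $P_m-P_{m'}$ and $\sum P_m$ are therefore all $\Upsilon\OO$. This forces $\Upsilon=0$. It remains to find a critical point.

\begin{lem}\label{forces}
Let $\gamma_0=|d-d_*|+\max_m\|f_m'-f_*'\|_\infty$. Uniformly in the outer parameters,
\begin{gather*}
Q_m/T=-\partial_{\lambda_m}E+o(1),\qquad\re\sum_mP_m/T=\partial_dE+o(1),\\
P_m/T=\pi\|f_*'\|_{L^2}^2\sum_{m'\ne m}\coth\frac{\zeta_m-\zeta_{m'}}2+P_*+O(\gamma_0)+o(1),
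\end{gather*}
where the constant $P_*$ is independent of $m$.
\end{lem}
\begin{proof}
The first formula follows from \eqref{virial} and \eqref{dE}. For $P_m$ we use \eqref{Fj} and the identity
\[
\eta_0(p_j)\Res_{p_j}\frac{\omega^2}{d\eta_0}=\Res_{p_j}\frac{\omega^2}{d\log\eta_0}-c_j^2,
\]
together with its analogue at $q_j$. Sum the residues belonging to a sheet $a$ by integrating over the circle of radius $1/M$ about $\tilde w_a$. On this circle $\omega/dw=-i+\sum_b\alpha_b/(w-\tilde w_b)$ up to a negligible error, and this is $O(\log T)$. Also $d\log\eta_0=(1+O(1/T))dw$ on even sheets and $d\log\xi_0=-(1+O(1/T))dw$ on odd ones. The terms $-2i\alpha_a$ cancel in each column, and we get
\[
P_m=2\sum_{a\in m}\sum_{b\ne a}\frac{\alpha_a\alpha_b}{\zeta_{ab}}-\frac2{n_m}\sum_lF_{m,l}^2+o(T).
\]
Here $\zeta_{ab}=\zeta_a-\zeta_b$ if $a$ and $b$ have the same parity, and $\zeta_{ab}=\zeta_a+\bar\zeta_b$ otherwise.

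The pairs of opposite parity, together with the last sum, contribute
\[
T\iint\frac{f_m'(t)\Phi'(s)}{2d+i(t-s)}\,dt\,ds-\pi\mu T\|f_m\|_{L^2}^2+o(T).
\]
This is $T(P_*+O(\gamma_0)+o(1))$. By \eqref{dE}, its sum over $m$ has real part $T\partial_dE+o(T)$. The pairs of equal parity cancel in $\sum P_m$, which proves the second formula.

Pairs of equal parity also cancel within a single column. For $m'\ne m$ put $\Delta=\zeta_m-\zeta_{m'}$. The matrix $1/(\Delta+\pi i(l-l'))$, with $l-l'$ even, is bounded on $\ell^2$. So we may replace $\alpha_{m,l}$ and $\alpha_{m',l}$ by one sequence sampled from $-\pi f_*'$, at a cost of $O(\gamma_0T)+o(T)$. After symmetrization in $l,l'$, the kernel is absolutely summable, with sum $\frac12\coth(\Delta/2)$. Since $f_*'$ is continuous, the third formula follows.
\end{proof}

The sum of hyperbolic cotangents equals $(\mathsf L\sigma)_m+O(|\sigma|^2)$, where
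\[
(\mathsf L\sigma)_m=\sum_{m'\ne m}\frac{\sigma_m-\sigma_{m'}}{2\sin^2(\pi(m-m')/M)} .
\]
The matrix $\mathsf L$ is positive definite on real vectors with zero sum. Use $\lambda'=\lambda-\lambda_*(d)\mathbf 1$ as a coordinate in place of $\lambda$, and consider the region
\[
|\re\sigma|\le s_1,\quad|\im\sigma|\le s_1,\quad|d-d_*|\le s_2,\quad|\lambda'|\le s_3,\quad\vartheta\in(\R/2\pi\mathbb Z)^M .
\]
Choose $s_1,s_2,s_3$ sufficiently small, in this order, and then $k$ large. By \eqref{dA} and Lemma \ref{forces}, the outward derivative of $\cA$ is positive on the face $|\re\sigma|=s_1$ and negative on the face $|\im\sigma|=s_1$. The derivatives of $T^{-2}\cA$ in $(d,\lambda)$ converge to those of $E$. So by Proposition \ref{saddle}, the outward derivative is positive on $|\lambda'|=s_3$ and negative on $|d-d_*|=s_2$. Lemma \ref{block} gives a critical point of $\cA$.

We have obtained a single-valued conformal harmonic map $X=(Z,h):\Sigma\to\R^3$. It is an immersion, because $B\ne0$ on the right half of $\Omega$ and $A\ne0$ on the left half. As $w\to\infty$, the primitives found in the proof of Proposition \ref{periods} give, after a translation,
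\[
Z=\tfrac12e^w(1+o(1))-\tfrac12e^{-\bar w}(1+o(1)),\qquad h=\im w+o(1).
\]
So $X$ is proper, hence complete, and it is asymptotic to $\mathcal H$.

\subsection{Embeddedness}
We treat the core, the necks and the sheets in turn.

\emph{The core.} By Lemma \ref{open}, the estimates for $\eta_0$ and $\xi_0$ apply equally to the primitives of $\phi_\pm$. So on the strip $|\re w|\le10$,
\[
Z=\tfrac12(e^w-e^{-\bar w})+O(\epsilon)\ \text{ in }C^1,\qquad dh=d\im w+O(\epsilon).
\]
Two points of the strip with the same height have imaginary parts differing by $O(\epsilon)$. On a rectangle of fixed size containing both, $X$ is $C^1$-close to a vertical translate of the embedding of $\mathcal H$. Hence $X$ is injective on the strip.

\emph{The necks.} Let $j$ have level $l$. Consider the annulus around its waist on which $|z|$ and $|z^*|$ are at most $|\delta_m|T^{-3}$. The other poles on its two sheets contribute $O(c_ln\log n/|\delta_m|)$ to $\Theta$, and all remaining poles contribute at most $T^C$. So by Lemma \ref{open}, uniformly on this annulus,
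\[
\phi_3=\hat c_j(1+o(1))\frac{dz}z,\qquad G:=\frac{e^wB}A=\mathrm{const}\cdot z\,(1+o(1)),
\]
and $|G|=1+o(1)$ where $|z|=|\tau_j|$. On a slightly smaller annulus, $dG/G=(1+o(1))dz/z$. Along a level curve of $h$ we have $dZ=-\frac12(G+1/\bar G)\im\phi_3$. So away from the boundary, each level set is one closed curve whose tangent turns monotonically through $2\pi$. It is therefore a convex Jordan curve, and $X$ embeds the annulus $|z|,|z^*|\le2|\delta_m|T^{-4}$.

\emph{The sheets.} On $\re w\ge5$, outside the discs of radius $2r$, we have $B=1+O(\epsilon)$ and $|\phi_-|\le2e^{-10}|\phi_+|$. Integrating horizontally, with detours around the discs, gives
\begin{equation}\label{graph}
|\log2Z-w|+|d\log Z-dw|\le1/100 .
\end{equation}
Any two points of this region are joined in it by a path of length at most $\pi/2$ times their distance. So $\log2Z$ is a bi-Lipschitz coordinate there. The same holds for $\log(-2Z)$ and $-\bar w$ on the left. Near the columns, $Z$ differs from $\eta_0$ or $\bar\xi_0$ by a tame amount, and $h$ differs from $u$ by $\OO$.

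Let $\Delta_j$ be the disc $\{Z_m(1+\delta_mx):|x-x_j|<T^{-4}\}$, and let $\Gamma_j$ be the embedded annulus bounded by the two curves above $\partial\Delta_j$ on the sheets of $j$. The part of $\Sigma$ with $|Z|\le e^6/2$ lies in the core. The part with $|Z|\ge e^6/2$ consists of the $\Gamma_j$ and two multi-valued graphs. For $\re\zeta\ge6$ and $l\in\mathbb Z$, let $h_l(\zeta)$ be the height of the point with $\log((-1)^l2Z)=\zeta+\pi il$, taken on the right for even $l$ and on the left for odd $l$. Then the $h_l(\zeta)$ are all the heights of these graphs above $Z=e^\zeta/2$, and $h_l(\zeta+2\pi i)=h_{l+2}(\zeta)$.

The domain of $h_l$ has holes, which are lifts of some of the $\Delta_j$. Extend $h_l$ over each hole as the minimal graph with the same boundary values. We claim that
\begin{equation}\label{order}
h_l>h_{l-1}\quad\text{on }\re\zeta\ge6,\text{ for all }l .
\end{equation}
By \eqref{graph} and the estimates for $h$, the difference exceeds $3$ on $\re\zeta=6$ and near infinity. Suppose it has a nonpositive minimum. By the strong maximum principle, the minimum is attained in the closure of a hole of $h_l$ or $h_{l-1}$. After a deck translation, this hole lies near $\zeta_m$ and belongs to a neck $j\in m$ of level $l-1$, $l$ or $l+1$.

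Suppose first that $1\le l\le k_m$. By \eqref{radii}, all such holes lie in the band $|n\log|x/r_l||\le1$. In this band and outside the holes of level $l'\in\{l-1,l,l+1\}$, we have $\log|x^n-y_{l'}|=n\log r_l+O(\log T)$. So \eqref{ulocal} and \eqref{profile} give
\[
h_{l'}=V_{l'}+\alpha_{l'}\log r_l+O(c_l\log T)\qquad(l'=l-1,\ l).
\]
By the maximum principle this also holds inside the holes. Now \eqref{el} gives $h_l-h_{l-1}=2c_lL_m+O(c_l\log T)>0$ throughout the band, a contradiction.

Suppose next that $l=k_m+1$. Then $h_l$ has negligible oscillation on $|x|<3$. By \eqref{ulocal}, the values of $h_{l-1}$ on the circle $|x-x_j|=T^{-3}$ exceed its values on the hole by at least $c_j(\log T-1)$. So the minimum is not attained in the closed hole. The case $l=0$ is the same. This proves \eqref{order}.

By the convex hull property, $\Gamma_j$ lies above $\bar\Delta_j$. By \eqref{order} and the maximum principle, its interior lies strictly between the two extended graphs that contain its boundary. Necks between the same two graphs lie above disjoint discs. Therefore $X$ is an embedding.

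\subsection{Conclusion}
The normal is horizontal exactly where $|G|=1$. This set consists of one unbounded curve in the core and one closed curve in each $\Gamma_j$. Put $Z_0=\frac12e^{dT-iT}$. Since $|\sigma_m|\le1/(2M)$, the waists lie in the required cylinders. For $e^6\le R'\le|Z_0|/2$, \eqref{graph} shows that $\{|Z|\le R'\}$ is the region of the $w$-plane between two nearly vertical curves, and that it contains none of the discs. This proves Theorem \ref{constr}. \qed

\section{Applications}\label{appl}
We now choose the numbers of necks so as to break all symmetries.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $M>\max(6,3N+2)$ to which Theorem \ref{constr} applies. Given a large $g$, let $k=\lfloor(2\mu g/M)^{1/3}\rfloor$, so that $g=Mk^3/(2\mu)+O(k^2)$. Take $k_1=k+1$ and $k_m=k$ for $m\ne1,3$. Choose $k_3\in\{k,k+1\}$ so that $\sum k_m\equiv g\pmod2$.

There are at least $k^{M-2}/C$ ways to choose odd integers $n_3,\dots,n_M$ within $k$ of $k^2/(2\mu)$ so that the products $k_mn_m$, $m\ge3$, are distinct. For each choice, the number $g'=g-\sum_{m\ge3}k_mn_m$ is odd and equals $(2k+1)k^2/(2\mu)+O(k^2)$. Since $k$ and $k+1$ are coprime, the equation $(k+1)n_1+kn_2=g'$ has a solution in odd integers $n_1,n_2=k^2/(2\mu)+O(k)$. Theorem \ref{constr} then gives a surface in $\mathcal E(1,g)$ with property (2).

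A similarity between two of these surfaces preserves their asymptotic helicoid $\mathcal H$. So it has one of the forms
\[
(Z,h)\mapsto(\pm e^{it}Z,\ t+h),\qquad(Z,h)\mapsto(\pm e^{it}\bar Z,\ t-h).
\]
It takes waists to waists. It also takes columns to columns, since horizontal distances are at most $2R/M$ within a column and at least $4R/M$ between columns. So the unordered list of the numbers $k_mn_m$ is an invariant of the similarity class. Each list arises from at most $M!$ of our choices. Hence there are at least $k^{M-2}/C\ge g^N$ similarity classes.

Finally, at least $M-4\ge3$ columns have a number of necks shared by no other column. A symmetry of the surface preserves each of these columns. A map of the second form acts on the $Z$-plane as a reflection, and so preserves at most two columns. A symmetry of the first form has $t=0$, because the union of the waists is compact. Since it preserves a column, it is the identity.
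\end{proof}

\appendix
\section{Three standard lemmas}\label{app}
We record the elementary facts used above. The first is the implicit function theorem with bounds.

\begin{lem}\label{IFT}
Let $K\ge1$, and let $\Psi$ be a $C^2$ map between Banach spaces, defined on the ball of radius $1/K$ about a zero $u_0$. Suppose $\|D\Psi(u_0)^{-1}\|\le K$ and $\|D^2\Psi\|\le K$. If $\|\Psi_1-\Psi\|_{C^1}\le\rho\le K^{-3}/16$, then $\Psi_1$ has a unique zero within $K^{-2}/4$ of $u_0$. This zero lies within $2K\rho$ of $u_0$, and $\|D\Psi_1^{-1}\|\le2K$ there.
\end{lem}
\begin{proof}
On the smaller ball, the map $u\mapsto u-D\Psi(u_0)^{-1}\Psi_1(u)$ has Lipschitz constant at most $1/2$, and it moves $u_0$ by at most $K\rho$.
\end{proof}

\begin{lem}\label{energy}
If the points $z_j\in\C$ are at mutual distance at least $2\rho$, and the real numbers $e_j$ sum to zero, then $-\sum_{j\ne j'}e_je_{j'}\log|z_j-z_{j'}|\ge\log\rho\sum e_j^2$.
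\end{lem}
\begin{proof}
Spread the charge $e_j$ uniformly on the circle of radius $\rho$ about $z_j$. The difference of the two sides is the logarithmic energy of this measure. It is nonnegative because the total charge is zero.
\end{proof}

The last is a case of Wa\.zewski's principle.

\begin{lem}\label{block}
Let $D^+$ and $D^-$ be products of closed Euclidean balls, and let $\mathbb T$ be a torus. Let $\cA$ be smooth near $D^+\times D^-\times\mathbb T$. Suppose its outward derivative is positive on every face coming from $D^+$ and negative on every face coming from $D^-$. Then $\cA$ has a critical point in the interior.
\end{lem}
\begin{proof}
Otherwise every trajectory of $-\nabla\cA$ leaves the region in finite time. It does so transversally, through $D^+\times\partial D^-\times\mathbb T$. The exit point therefore depends continuously on the initial point. Restricting to a copy of $D^-$ and projecting, we obtain a retraction of $D^-$ onto its boundary, which is impossible.
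\end{proof}

\end{document}
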